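\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\bf C}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\cE}{{\cal E}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Riem}{{\rm Riem}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Av}{{\rm Av}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}

\begin{document}

\title{Volume estimates for K\"ahler-Einstein threefolds: the collapsing case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we estimate the volume of the region of large curvature in a K\"ahler-Einstein manifold of complex dimension three, assuming nothing about the volumes of balls. For a compact Riemannian manifold $M$ and $r>0$, put $K_r=\{|\Riem|\ge r^{-2}\}$ and let $Z_r$ be the set of points within distance $r$ of $K_r$. On a K\"ahler threefold with $\Ric=\lambda g$ there is a pointwise identity
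\begin{equation}\label{CW}
|\Riem|^2\,dv=A_0\,c_2\wedge\omega+A_1\lambda^2\,dv,
\end{equation}
where $c_2$ is the second Chern form and $A_0,A_1$ are universal constants. So $E(M)=\int_M|\Riem|^2$ depends only on the Chern classes and the K\"ahler class.

Chen and Donaldson \cite{CD1} proved that $\Vol(Z_r)\le C(E(M)r^4+b_2(M)r^6)$ when $\lambda\ge0$. Their constant $C$ depends on a non-collapsing bound $\Vol\,B(x,r)\ge\kappa r^6$. The non-collapsed theory has since been extended to all dimensions and to general Einstein metrics \cite{CD2,CN1,CN2,JN}. All of this work depends on $\kappa$, because it relies on limit spaces being nearly conical at most scales. Such a bound is available for Fano manifolds. It fails for many degenerations of Calabi-Yau manifolds and of manifolds of general type. We show that it is not needed.

\begin{thm}
There is an absolute constant $C$ such that, for every compact K\"ahler-Einstein threefold $M$ and every $r>0$,
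$$\Vol(Z_r)\le C\left(E(M)\,r^4+b_2(M)\,r^6\right).$$
\end{thm}

The Einstein constant, the diameter and the K\"ahler class are arbitrary. In any polarised degeneration, for example, the curvature is bounded by $r^{-2}$ on all $r$-balls centred outside a set of volume $O(r^4)$, uniformly in the family. Thus, away from a set of arbitrarily small volume, any collapsing takes place with bounded curvature and is described by the theory of Cheeger and Gromov \cite{CG}.

One can instead fix the complex structure and let the K\"ahler class degenerate. This gives an application to Kobayashi's conjecture that a Calabi-Yau manifold is never hyperbolic.

\begin{thm}
Let $M$ be a compact K\"ahler threefold with $c_1(M)=0$ and $h^{1,1}(M)\ge2$. Then there is a non-constant holomorphic map $\bC\rightarrow M$.
\end{thm}

The earlier results known to us produce rational curves, under stronger hypotheses. Heath-Brown and Wilson \cite{HW} treat Picard number greater than $13$. Diverio and Ferretti \cite{DF} treat $b_2>4$, given a non-zero nef divisor which is not ample.

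Both theorems come from a local statement. We write $\Av_U$ for the mean value over $U$ and define the normalised energy by
$$E(x,r)=r^4\,\Av_{B(x,r)}|\Riem|^2 .$$
Following \cite{CD1}, say that an open set $U$ {\it carries homology} if the map $H^2_c(U,\bR)\rightarrow H^2(U,\bR)$ is non-zero. This property passes to larger open sets, and at most $b_2(M)$ disjoint open subsets of a compact manifold $M$ can have it.

\begin{thm}
There are absolute constants $\delta,C>0$ with the following property. If a ball $B(x,r)$ in a complete K\"ahler-Einstein threefold does not carry homology and $E(x,r)\le\delta$, then $r^4|\Riem|^2\le C\,E(x,r)$ on $B(x,r/2)$.
\end{thm}

In particular the approximate monotonicity of normalised energy proved in \cite{CD1} holds with a linear modulus that does not depend on $\kappa$.

In real dimension four, where the $L^2$ norm of the curvature is scale invariant, the corresponding statement is due to Anderson \cite{A92}. It was strengthened by Cheeger and Tian \cite{CT}, who raised the question of collapsed $\epsilon$-regularity in higher dimensions. Their stronger form does not extend directly \cite{GJ}. Naber and Zhang \cite{NZ} have a different criterion, which assumes that the local fundamental group accounts for all the collapsing. In real dimension six the $L^2$ norm is too weak for Moser iteration, and Theorem 3 is false for general Einstein metrics (see Section 4).

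We prove Theorem 3 in Section 2. A minimal counterexample can be unwound to $\bC^3$, away from a closed set $S$ of codimension at least four, and the collapsing is recorded by a Lie group $G$ of Euclidean motions. We argue according to the dimension of the orbits of $G$ in $S$. The main difficulty is to show that the collapsed fibres cannot shrink further as one approaches $S$ through an unbounded number of scales.

Several ideas are borrowed. The reduction of the energy to a boundary integral is from \cite{CD1}, and slicing with a transgression form is from \cite{CCT}. Local groups of deck transformations go back to Gromov and Fukaya \cite{F}. The summability of curvature over a neck region is modelled on \cite{JN}. Theorems 1 and 2 are deduced in Section 3, and Section 4 contains some remarks.

\section{Proof of Theorem 3}

\subsection{Limits with small energy}

Let $\rho(x)$ be the supremum of those $s$ for which $|\Riem|\le s^{-2}$ on $B(x,s)$. This is a $1$-Lipschitz function. The refined Kato inequality for Einstein metrics \cite{BKN,CGH} reads $|\nabla\Riem|^2\ge\frac75|\nabla|\Riem||^2$ in real dimension six. With the Bochner formula it gives
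\begin{equation}\label{Kato}
\Delta|\Riem|^{3/4}\ge-C|\Riem|^{7/4}
\end{equation}
in the weak sense. The mean value inequality needs only a lower Ricci bound \cite{SC}, so
\begin{equation}\label{MV}
|\Riem|^p(x)\le C\,\Av_{B(x,s)}|\Riem|^p\qquad (s\le\rho(x),\quad p=\tfrac34,\,2).
\end{equation}

Let $P_t$ be the heat semigroup. Given a function $\mu\ge0$, put
$$\cE(x,s)=s^4P_{s^2}\mu(x).$$
We use the Harnack inequality and the two-sided Gaussian bounds of Li and Yau \cite{LY}, for $\Ric\ge-1$ and $s\le1$. These also need no volume assumption. They imply the following.
\begin{itemize}
\item[(H1)] If $d(x,x')\le As$ and $s/A\le s'\le s/2$, then $\cE(x',s')$ and $s^4\Av_{B(x,As)}\mu$ are at most $C(A)\cE(x,s)$.
\item[(H2)] If $s'\le s/2$, the complement of $B(x,s)$ contributes at most $CP_{s^2}\mu(x)$ to $P_{s'^2}\mu(x)$.
\end{itemize}

\begin{defn}
A {\rm degenerating sequence} consists of complete pointed K\"ahler-Einstein threefolds $(M_i,x_i)$, positive numbers $\delta_i\rightarrow0$ and $L_i\rightarrow\infty$, and bounded open sets $B_i\supset B(x_i,L_i)$ which do not carry homology. With $\mu=\delta_i^{-1}1_{B_i}|\Riem|^2$, we require that
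\begin{itemize}
\item[(a)] $\cE(x_i,1)$ and $\rho(x_i)$ are bounded, and the Einstein constants tend to $0$;
\item[(b)] $\cE(x,s)\ge1$ whenever $x\in B(x_i,L_i)$ and $2\rho(x)\le s\le1$.
\end{itemize}
\end{defn}

\begin{lem}
If Theorem 3 is false then there is a degenerating sequence.
\end{lem}

By (\ref{MV}), failure gives balls $B_i=B(p_i,1)$ which do not carry homology, with $E(p_i,1)\rightarrow0$ and $\sup_{B(p_i,3/4)}|\Riem|\rightarrow\infty$. The Einstein constants then tend to zero. Minimise $s^4P_{s^2}(1_{B_i}|\Riem|^2)(x)$ over the compact set of pairs with
$$|\Riem|(x)\ge s^{-2},\qquad 0<s\le\theta_i(1-d(p_i,x)).$$
If $\theta_i\rightarrow0$ slowly enough, this set is non-empty and the minimum $\delta_i'>0$ tends to zero. Let $(x_i,s_i)$ be a minimiser, rescale so that $s_i=1$, and put $L_i=1/(4\theta_i)$. For $x,s$ as in (b) there is a point $x'$ within $s/2$ of $x$ such that $(x',s/2)$ is a competitor. By (H1), both conditions hold with $\delta_i=c\delta_i'$, for an absolute $c>0$. This proves the lemma.

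\medskip

The rest of Section 2 shows that degenerating sequences do not exist. We pass to subsequences freely, and write $V_i=\Vol\,B(x_i,1)$. Integrating (b) against the heat kernel based at $x_i$, and using the semigroup property, gives
\begin{equation}\label{Mink}
\Vol\left(\{\rho\le t\}\cap B(x_i,R)\right)\le C_R\,t^4V_i .
\end{equation}
By (\ref{MV}) and elliptic estimates, the curvature and all its derivatives tend to zero on $\{\rho\ge t\}\cap B(x_i,R)$, for fixed $t$ and $R$.

\begin{prop}
Given a degenerating sequence, there are a non-empty closed set $S\subset\bC^3$, a closed group $G$ of holomorphic isometries preserving $S$, and local diffeomorphisms $f_i$ into $M_i$, defined on open sets exhausting $\bC^3\setminus S$, with the following properties. Convergence is uniform on compact subsets of $\bC^3\setminus S$.
\begin{enumerate}
\item The pulled-back K\"ahler structures converge smoothly to the flat one, and $\rho\circ f_i\rightarrow\dist(\cdot,S)$.
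\item If $f_i(v_i)=f_i(w_i)$, with $v_i,w_i$ in a fixed compact set, there are unique {\rm deck transformations} $g_i$, defined on exhausting subsets, with $f_ig_i=f_i$ and $g_iv_i=w_i$. The group $G$ consists of the limits of deck transformations.
\item We have $d(f_iv,f_iw)\rightarrow\dist(v,Gw)$. Each set $\{\rho\ge t\}\cap B(x_i,R)$ eventually lies in the image of a fixed compact set. Thus $M_i$ converges to $\bC^3/G$ in the pointed Gromov-Hausdorff sense.
\item For fixed $v,s$ and large $i$, the number of deck transformations moving $v$ by at most $s$ is comparable to $s^6/\Vol\,B(f_iv,s)$, with absolute constants.
\item The $t$-neighbourhood of $S$ has volume $O(t^4)$ in each ball.
\item The functions $\mu\circ f_i$ converge to a function $m$, and
$$\sup_{B(v,s)\setminus S}m\le C\limsup\Av_{B(f_iv,3s)}\mu$$
with $C$ absolute.
\end{enumerate}
\end{prop}

For a tangent vector $v$, let $\sigma(v)$ be the minimum of $\rho$ on the geodesic $\exp(tv)$, $0\le t\le1$. A geodesic which meets $\{\rho\le t\}$ stays in $\{\rho\le2t\}$ for a length $t$. By (\ref{Mink}) and the invariance of Liouville measure, the vectors over $B(x_i,1)$ with $|v|\le R$ and $\sigma\le t$ have measure at most $C_Rt^3V_i$. So we can choose $x_i'\in B(x_i,1)$ such that $\int\sigma^{-5/2}$ stays bounded on each fixed ball in $T_{x_i'}M_i=\bC^3$.

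Where $\sigma$ is bounded below, the exponential map becomes isometric in the limit. Hence $\sigma$ converges to a $1$-Lipschitz function, whose zero set $T$ has dimension at most $7/2$. Generic triangles miss $T$. So for every convex open set $Q$, the set $Q\setminus T$ is connected and simply connected, and its length metric is Euclidean. The limit of $\rho\circ\exp$ therefore extends to a $1$-Lipschitz function $\bar\rho$ on $\bC^3$. Let $S\subset T$ be its zero set.

We extend the exponential map across $T\setminus S$. Cover a compact subset of $\bC^3\setminus S$ by finitely many balls $Q_a=B(v_a,\bar\rho(v_a)/4)$ with $v_a\notin T$. Let $\phi_a:2Q_a\rightarrow M_i$ be the exponential map centred at $\exp v_a$, in the parallel transported frame. By simple connectivity, on compact subsets of $Q_a\setminus T$ and for large $i$ we can write $\exp=\phi_a\chi_a$, with $\chi_a$ tending to the identity.

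The maps $\chi_b\chi_a^{-1}$ extend over the convex overlaps, as lifts of $\phi_a$ through $\phi_b$. They tend to the identity and satisfy the cocycle condition. Gluing slightly smaller balls by these maps gives a manifold immersed in $M_i$. A partition of unity identifies it with a neighbourhood of our compact set, and this defines $f_i$.

Clearly $\bar\rho\le\dist(\cdot,S)$. If the inequality were strict at $v$, the curvature would tend to zero on a ball about $f_iv$ of radius greater than $\bar\rho(v)$, which is impossible. This proves item 1, and shows that $S\neq\emptyset$.

Item 2 follows by lifting paths, since $\bC^3\setminus S$ is simply connected and lifts preserve $\rho$. For item 3, apply the segment inequality \cite{CC} to $\rho^{-1}$, using (\ref{Mink}). Any two small balls of fixed size in $\{\rho\ge t\}$ are joined by a minimal geodesic along which $\int\rho^{-1}$ is bounded. On this geodesic $\rho$ is bounded below, so it lifts.

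Let $n(s)$ be the number in item 4. Covering a Euclidean ball by smaller ones gives $n(10s)\le Cn(s)$. Over $B(f_iv,s)\cap\{\rho\ge t\}$, the multiplicity of $f_i$ on $B(v,3s)$ lies between $n(s)$ and $n(10s)$. The omitted sets have negligible volume as $t\rightarrow0$, which gives item 4. The same count bounds mean values upstairs by mean values downstairs. So (\ref{Mink}) gives item 5.

Finally $\delta_i^{-1/2}\Riem$ satisfies a linear elliptic equation, so $\mu\circ f_i$ converges off $S$. The limit $m$ is locally integrable on $\bC^3$, and $m^{3/8}$ is subharmonic off $S$ by (\ref{Kato}). Its integral over the $t$-neighbourhood of $S$ is locally $O(t^{5/2})=o(t^2)$. Hence it is subharmonic across $S$, and item 6 follows. This proves Proposition 1.

\medskip

We shall use this proposition uniformly over smaller balls. Consider pairs $(x,s)$ with $s\le1$ for which $d(x,x_i)$, $\cE(x,s)$ and $\rho(x)/s$ obey fixed bounds. After rescaling, any sequence of such pairs is again a degenerating sequence. So for large $i$ each such pair has a {\it chart}: a map with the properties in Proposition 1, up to errors which tend to zero uniformly.

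Item 5 and general position give the following, in units where $s=1$.
\begin{itemize}
\item[(Q)] There is $a_0>0$ such that each unit ball in a fixed bounded region meets $\{\rho\ge a_0\}$. Given $a,R>0$ there is $a'>0$ such that, for $j\le2$, every $j$-sphere in the part $B(v,R)\cap\{\rho\ge a\}$ of a chart contracts in $B(v,R+1)\cap\{\rho\ge a'\}$. For $j=0$ the path can be chosen with length at most the distance plus $1$. Loops of bounded length contract by homotopies with bounded Lipschitz constant.
\end{itemize}
To see this, move the sphere into the $2$-skeleton of a fine grid and take the cone from a generic point. The cone has dimension at most three, so it keeps a definite distance from $S$.

We shall also develop paths into Euclidean space, by rolling. The curvature of the associated affine connection is $\Riem$, which gives a second fact.
\begin{itemize}
\item[(D)] Suppose two paths are joined, with fixed ends, by a homotopy $[0,1]^2\rightarrow M$ with Lipschitz constant $O(s)$ on which $s^2|\Riem|\le\beta$. Then the final frames of their developments differ by a rotation $O(\beta)$ and a translation $O(\beta s)$.
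\end{itemize}

\subsection{The main argument}

Among all degenerating sequences and their limits, choose one for which $q=\dim G$ is {\it least}. Let $p\in S$ and let $d$ be the dimension of the orbit $Gp$. By item 5, $d\le2$. Move the base points so that $x_i$ converges to the image of $p$, and $\rho(x_i)\rightarrow0$. Choose a small $r>0$ and rescale lengths by $r^{-1}$. We still have a degenerating sequence, with the same $q$. If $r$ is small enough then $Gp$ has an embedded tubular neighbourhood of radius $1000$, in which all orbits have dimension at least $d$.

Fix a large number $K$. For $x\in B(x_i,10)$ and dyadic $s\le1$, call $(x,s)$ {\it tame} if $\cE(x,s')\le K$ for all dyadic $s'\in[s,1]$. Let $T_A$ be the set of points $z$ such that
\begin{equation}\label{near}
d(z,x)\le As,\qquad\rho(z)\ge s/A
\end{equation}
for some tame pair $(x,s)$.

\begin{prop}
For fixed $K$ and $A$,
$$\int_{T_A}(\rho^4\mu)^{3/8}\rho^{-4}\le CV_i,\qquad
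\lim_{\epsilon\rightarrow0}\limsup_{i\rightarrow\infty}\frac1{V_i}\int_{T_A\cap\{\rho\le\epsilon\}}\mu=0 .$$
\end{prop}

Let $\beta(x,s)$ be the supremum of $s^2|\Riem|$ on $B(x,Rs)\cap\{\rho\ge s/R\}$. For each dyadic $s$, let $X_s$ be any $s$-separated set of points $x$ such that $(x,s)$ is tame and $\rho(x)\le s$. For these pairs $\beta$ is small, so $\beta\le\beta^{3/4}$. By (\ref{MV}) and Proposition 2, the left hand side below is at most $C(K,R)\delta_i^{3/8}V_i$. We can therefore let $R=R_i$ tend to infinity so slowly that, for all choices of the $X_s$,
\begin{equation}\label{Carleson}
\sum_s\sum_{x\in X_s}\beta(x,s)\,s^{-4}\,\Vol\,B(x,s)\le\delta_i^{1/3}V_i .
\end{equation}

Call $(x,s)$ {\it controlled} if it is tame and
$$\sum_{s\le s'\le1}\beta(x,s')\le\delta_i^{1/4},$$
the sum being over dyadic scales. Define $N_A$ by (\ref{near}), using controlled pairs. For large $K$ and $i$, every pair $(x,1)$ is controlled.

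The next proposition says that the collapsed fibres do not shrink at controlled scales.

\begin{prop}
There is $c>0$, independent of $K$, such that for large $i$ every controlled pair with $\rho(x)\le s$ satisfies
$$\Vol\,B(x,s)\ge c\,s^{6-d}V_i .$$
\end{prop}

We also need to move loops and surfaces out of $N_A$ into a region where $\rho$ is bounded below. Write $B(t)=B(x_i,t)$, and $|\gamma|$ for length.

\begin{prop}
Given $K$ and $A$, there are $A',C,\kappa>0$ such that the following hold for each small dyadic $\epsilon$ and all large $i$.
\begin{enumerate}
\item Every loop $\gamma$ in $N_A\cap B(3)$ with $|\gamma|\ge1$ is homotopic in $N_{A'}\cap B(4)$ to a loop $\gamma^*$ in $\{\rho\ge\kappa\epsilon\}$ with $|\gamma^*|\le24|\gamma|$. The homotopy has area at most $C\epsilon|\gamma|$.
\item Every integral $2$-chain in $N_A\cap B(7)$ with boundary in $\{\rho\ge\epsilon\}$ is homologous in $M_i$, with its boundary fixed, to a chain in $\{\rho\ge\kappa\epsilon\}\cap B(8)$.
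\end{enumerate}
\end{prop}

These three propositions are proved in 2.3--2.5. Assuming them, we now obtain a contradiction.

Call $x\in B(3)$ {\it stopped} if $(x,s)$ fails to be controlled for some dyadic $s\in[\rho(x),1]$, and let $s_x$ be the largest such $s$. Points which are not stopped lie in $N_2$. A stopped point is of the {\it first kind} if $\cE(x,s_x)>K$, and otherwise of the {\it second kind}. By volume doubling, Proposition 3 applies at all scales from $s_x$ to $1$.

At a point of the first kind the larger scales are tame. So (H2) gives an absolute constant $A_2$ such that, when $K$ is large,
\begin{equation}\label{first}
\int_{B(x,A_2s_x)}\mu\ \ge\ C^{-1}Ks_x^{-4}\,\Vol\,B(x,s_x)\ \ge\ cK\,s_x^{2-d}V_i .
\end{equation}
On the other hand $\int_{B(10)}\mu\le CV_i$. None of these constants depends on $K$.

\subsubsection*{The case $d=2$}

The supremum of $|\Riem|$ on $B(1)$ tends to infinity. Maximising $(2-d(x_i,x))^2|\Riem|(x)$ over $B(2)$ gives a point at which $\rho^2|\Riem|$ is bounded below. By (H1) and (\ref{MV}) we have $\rho^2|\Riem|\rightarrow0$ on $N_2$, so this point is stopped. It is not of the first kind if $K$ is large, by (\ref{first}). By Proposition 3 and (\ref{Carleson}), its sum $\sum_{s\ge s_x}\beta(x,s)$ is $O(\delta_i^{1/3})$. So it is not of the second kind either, a contradiction.

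\subsubsection*{The case $d=1$}

{\it Step 1: a hypersurface with no stopped points.} Let $\psi$ be a smooth approximation to $d(x_i,\cdot)$ with $|\nabla\psi|\le2$. By (\ref{first}) and the Vitali covering lemma, the values of $\psi$ at points of the first kind form a set of measure at most $C/K$. Fix $K$ so that this is less than $1/4$.

For the second kind, divide $[1,2]$ into intervals of length $2s$, for each dyadic $s<1$. On each interval $J$ let $F_s$ be the supremum of $\beta(x,s)$ over points of the second kind with $\psi(x)\in J$ and $s_x\le s$. Points chosen over alternate intervals are $s$-separated. Thus Proposition 3 and (\ref{Carleson}) give $\sum_s\int F_s=O(\delta_i^{1/3})$. At each value taken by a point of the second kind we have $\sum_sF_s\ge\frac12\delta_i^{1/4}$. So the measure of these values tends to zero.

By the coarea formula there is a regular level set $\Sigma=\{\psi=t\}\subset N_2$, with $t\in[1,2]$, such that
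\begin{equation}\label{slice}
\int_\Sigma\mu\le C\int_{N_2\cap B(3)}\mu\le C(m_0+o(1))V_i .
\end{equation}
Here $m_0$ is the supremum of $m$ on $B(p,10)$, and $C$ is absolute. The second inequality uses Proposition 2. Put $D=\{\psi\le t\}$.

\medskip

{\it Step 2: a finite cover.} Choose an element $\tau$ on a one-parameter subgroup of $G$ which moves $p$ a length $100$ along its orbit. Take the tube of radius $10$ about this arc and glue its ends by $\tau$. We obtain a flat K\"ahler manifold $W$, which is a disc bundle over a circle. Since $\tau$ is a limit of deck transformations, a small adjustment makes $f_i$ well defined on exhausting subsets of $W\setminus S$.

By items 1 and 3 of Proposition 1, this map is proper over $\{\rho>\epsilon\}\cap B(9)$, for each fixed $\epsilon$ and large $i$. So it is a finite covering there. Its degree $n_i$ is constant, by the connectivity in (Q), and $n_iV_i\le C$.

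Since $S$ has codimension at least four, $H^2(W\setminus S,\bR)=0$ and $H^1(W\setminus S,\bR)=\bR$. The flat K\"ahler form on $W$ has a primitive bounded by an absolute constant, by integration along the radii of the discs. Hence so does $f_i^*\omega$, on each compact subset of $W\setminus S$ and for large $i$. Average this primitive over the sheets, and sum the standard generator of $H^1(W,\bZ)$ over the sheets. On $\{\rho>\epsilon\}\cap B(9)$ we obtain $1$-forms $a,b$ with
\begin{equation}\label{ab}
da=\omega,\quad|a|\le C,\qquad db=0,\quad|b|\le Cn_i .
\end{equation}
The constants are absolute and $b$ has integral periods. The same transfer shows that, if $\epsilon'$ is small enough, any closed $1$-form on $\{\rho>\epsilon'\}\cap B(5)$ is cohomologous on $\{\rho\ge\epsilon\}\cap B(4)$ to a multiple of $b$.

\medskip

{\it Step 3: a primitive on $D$.} Apply the first part of Proposition 4 with $A=2$, and fix $\epsilon$ with $C\epsilon\le1$. Put $U=\{\rho\ge\kappa\epsilon\}\cap B(4)$. Take $A''\ge A'$ so large that $N=N_{A''}\cap B(5)$ contains $U$, and that closed $1$-forms on $N$ restrict to multiples of $[b]$ on $U$.

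By the second part of Proposition 4 and (\ref{ab}), the form $\omega$ has zero integral on all $2$-cycles in a neighbourhood of $\overline N$. So there is a $1$-form $\alpha_1$ on $M_i$ with $d\alpha_1=\omega$ near $\overline N$. The form equal to $\omega-d\alpha_1$ on $D$ and to zero elsewhere is smooth, closed and compactly supported. Since $B_i$ does not carry homology, it equals $d\alpha_2$ on $B_i$. Thus $\alpha=\alpha_1+\alpha_2$ is a primitive of $\omega$ on $D\cup N$. For some real number $t_i$, the form $\alpha-a-t_ib$ is exact on $U$. We have no bound on $t_i$.

\medskip

{\it Step 4: the boundary integral.} By the second part of Proposition 4, $b$ has zero integral on any cycle in $U$ which bounds in $N$. So $\gamma\mapsto\int_{\gamma^*}b$ defines a class in $H^1(\Sigma,\bZ)$. Represent it by a closed form $b'$. By Stokes' theorem, (\ref{ab}) and the first part of Proposition 4, every loop in $\Sigma$ satisfies
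$$\left|\int_\gamma b'\right|\le Cn_i|\gamma|,\qquad\left|\int_\gamma(\alpha-t_ib')\right|\le C|\gamma|,$$
with absolute constants. (For a short loop, pass to a multiple.)

If a $1$-form $\phi$ has $|\int_\gamma\phi|\le L|\gamma|$ for all loops, then $|\phi+du|\le L$ for some Lipschitz function $u$. Indeed one can take $u$ to be the infimum of $L|\gamma|-\int_\gamma\phi$ over paths from a base point in each component. Since $c_2$ is closed, it follows that
$$\left|\int_\Sigma c_2\wedge b'\right|\le Cn_i\delta_i\int_\Sigma\mu,\qquad
\left|\int_\Sigma c_2\wedge(\alpha-t_ib')\right|\le C\delta_i\int_\Sigma\mu .$$
The first integral is an integer, and it tends to zero by (\ref{slice}). So it vanishes, and the unknown number $t_i$ drops out:
$$\left|\int_Dc_2\wedge\omega\right|=\left|\int_\Sigma c_2\wedge\alpha\right|\le C\delta_i(m_0+o(1))V_i .$$

The Einstein constant satisfies $\lambda_i^2\le C\delta_i(m_0+o(1))$, since $\lambda_i^2\le C|\Riem|^2$ everywhere. So (\ref{CW}) gives $\limsup\Av_{B(1)}\mu\le Cm_0$. Now undo the rescaling by $r^{-1}$. Since $m$ is locally bounded, we have shown that
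\begin{equation}\label{bounded}
\limsup_{i\rightarrow\infty}\Av_{B(x_i,r)}\mu\le C
\end{equation}
for all small $r$, with $C$ independent of $r$. The Gaussian upper bound and (H2) now give $\limsup\cE(x_i,s)\le Cs^4$ for small $s$. This contradicts (b), because $\rho(x_i)\rightarrow0$.

\subsubsection*{The case when $d=0$ at every point of $S$}

We claim that a point $v$ with discrete orbit lies in $S$ exactly when its stabiliser is non-trivial. If the stabiliser is trivial, a ball about the corresponding point of $M_i$ converges to a Euclidean $6$-ball. The curvature is then bounded there \cite{Co,A90}, so $v\notin S$. Conversely, suppose $v\notin S$ has non-trivial stabiliser. Deck transformations act freely, so the injectivity radius at $f_iv$ tends to zero. The volumes of balls about $f_iv$ then tend to zero. But near $v$ the deck transformations with small displacement form a finite group, since $Gv$ is discrete. This group fixes the centre of mass of an orbit, so it is trivial, which contradicts item 4 of Proposition 1.

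The points with discrete orbit form the fixed set of the identity component of $G$. By the claim, $S$ is a locally finite union of complex affine subspaces. These are points or lines, by item 5.

Suppose that $p$ is isolated in $S$. Repeat Steps 2--4 with $W$ a ball about $p$ and $b=0$. Now $\rho$ is bounded below on $\Sigma$, so no pushing is needed and we can take $N=\{\rho>\epsilon\}\cap B(5)$. We obtain (\ref{bounded}) and the same contradiction.

Otherwise choose a generic point $p$ on a line in $S$. Near $p$ we have coordinates $(y,z)\in\bC\times\bC^2$ with $S=\{z=0\}$, in which the stabiliser acts by unitary maps of $z$. As in Step 2, $f_i$ is a finite covering away from $S$, of degree $n_i\ge2$, and $n_iV_i\le C$. Average $y$, $|z|$, $\partial_y$ and the radial vector field in $z$ over the sheets. Extend the two functions across the region where $\rho$ is small, as smooth functions with bounded gradient.

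For small regular values $w$, the set $Y_w=\{y=w,\ |z|\le1\}$ is a compact $4$-manifold. Its boundary is covered $n_i$ times by a nearly round $3$-sphere. On this boundary the two vector fields are independent over $\bC$, so Chern's transgression formula gives
$$\int_{Y_w}c_2-\int_{\partial Y_w}\Pi\in\bZ .$$
Here $\Pi$ is a universal expression in the orthonormalised fields, their covariant derivatives and the curvature. In the flat model the integral of $\Pi$ over the sphere is $\pm1$. Hence $\int_{\partial Y_w}\Pi=\pm(1+o(1))/n_i$, and $|\int_{Y_w}c_2|\ge1/(2n_i)$. Integrating in $w$ gives $\int_{B(10)}|\Riem|^2\ge cV_i$. This is impossible, since $\delta_i\rightarrow0$.

\medskip

This proves Theorem 3, given Propositions 2, 3 and 4.

\subsection{Curvature at tame scales}

Here we prove Proposition 2. Constants may depend on $K$ and $A$. By (H1), (H2) and (\ref{MV}), on any set $T_{A'}$ we have
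$$\mu\le C\rho^{-4},\qquad P_t\mu\le C(t+\rho^2)^{-2}\quad(t\le\tfrac14).$$
By (b), $P_t\mu\ge t^{-2}$ for $4\rho^2\le t\le1$. We use the energy itself to build a barrier:
$$h=\int_0^{1/4}t^{3/4}P_t\mu\,dt,\qquad
-\Delta h=\frac34\int_0^{1/4}t^{-1/4}P_t\mu\,dt-4^{-3/4}P_{1/4}\mu .$$
On $T_{A'}$ these formulae and the interior gradient estimate give
\begin{equation}\label{barrier}
h\le C\rho^{-1/2},\qquad|\nabla h|\le C\rho^{-3/2},\qquad-\Delta h\ge c\rho^{-5/2}-C .
\end{equation}
By (\ref{Kato}), the function $u=\mu^{3/8}\le C\rho^{-3/2}$ satisfies $\Delta u\ge-o(1)\rho^{-2}u$ there.

Let $l(z)$ be the infimum of $s+d(z,x)/100$ over tame pairs $(x,s)$. Take $L$ large, so that $\rho\ge2l/L$ on $T_A$. A partition of unity at scale $\rho$ gives a function $\zeta_1$ which equals $1$ where $\rho\ge2l/L$ and $0$ where $\rho\le l/(2L)$, with $\rho|\nabla\zeta_1|+\rho^2|\Delta\zeta_1|\le C$. Multiply it by a cut-off with bounded gradient and Laplacian \cite{CC}, equal to $1$ on a fixed ball containing $T_A$. The product $\zeta$ is supported in some $T_{A'}$.

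Let $\Lambda$ be the part of this support where $l/(2L)\le\rho\le2l/L$. We claim that $\int_\Lambda\rho^{-4}\le CV_i$. It suffices to consider points $z\in\Lambda$ at which $l=l(z)$ is small. At such a point $\cE(z,l)$ is bounded independently of $L$, while $\cE(z,4l/L)\ge1$. If $L$ is large, (H2) shows that at least half of the latter comes from $B(z,l)$. So
$$l^{-4}\Vol\,B(z,l)\le C\int_{B(z,l)}\mu .$$
Since $l$ is $1/100$-Lipschitz, a Vitali covering proves the claim.

Now integrate by parts:
$$\int\zeta u(-\Delta h)=-\int\zeta h\,\Delta u+\int u\,(2\nabla\zeta\cdot\nabla h+h\Delta\zeta).$$
The first term on the right is at most $o(1)\int\zeta u\rho^{-5/2}$. The second is at most $C\int_\Lambda\rho^{-4}+C\int_{T_{A'}}\rho^{-3}$, which is $O(V_i)$ by the claim and (\ref{Mink}). With (\ref{barrier}) we get $\int\zeta u\rho^{-5/2}\le CV_i$. This is the first assertion.

For the second it is now enough to show that $\rho^4\mu(z_i)\rightarrow0$ whenever $z_i\in T_A$ and $\rho(z_i)\rightarrow0$. Rescale so that $\rho(z_i)=1$. We obtain a degenerating sequence in which $\limsup\Av_{B(z_i,s)}\mu\le Cs^{-4}$ for all $s\ge1$. By item 6 of Proposition 1, its limit $m$ vanishes identically, as required.

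\subsection{Volumes at controlled scales}

Here we prove Proposition 3. Write $s=2^{-n}$, $s_k=2^{-k}$ and $\beta_k=\beta(x,s_k)$, so that $\sum_{k\le n}\beta_k=o(1)$. Constants multiplying the $\beta_k$ may depend on $K$.

Using (Q), choose a {\it ladder}: points $z_k\in B(x,s_k)$, and paths from $z_k$ to $z_{k-1}$ of length at most $4s_k$, along which $\rho/s_k$ is bounded below. Fix a frame at $z_n$. A deck transformation $g$ of the chart at $(x,s_k)$ corresponds to a loop at $z_k$, which we choose as in (Q). Go up the ladder from $z_n$ to $z_k$, round this loop and back down. Developing this path gives a Euclidean motion $h_k(g)$. Put $|g|_k=|h_k(g)(0)|$, and let $\Gamma_k$ be the set of deck transformations with $|g|_k\le100s_k$.

Charts at adjacent scales are identified by lifting along the ladder. This gives inclusions $\Gamma_{k+1}\subset\Gamma_k$, compatible with products. By (Q) and (D),
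\begin{equation}\label{hom}
h_k(gg')\approx h_k(g)h_k(g'),\qquad h_k\approx h_{k+1}\ \mbox{ on }\Gamma_{k+1},
\end{equation}
with errors $O(\beta_k)$ in rotation and $O(\beta_ks_k)$ in translation. Let $F=\{g:|g|_n\le s\}$. By item 4 of Proposition 1, it is enough to prove
\begin{equation}\label{count}
\#\Gamma_0\ge c\,s^{-d}\,\#F .
\end{equation}

{\it Step 1: lengths of words.} Call $g\in\Gamma_n$ a {\it letter} if $|g|_n\le3s$. Split a word in half and apply (\ref{hom}) inductively. A product $g$ of at most $2^j$ letters then lies in $\Gamma_{n-j}$, with
$$|g|_{n-j}\le\Big(3+C\sum_{k\ge n-j}\beta_k\Big)s_{n-j}.$$
So a product of $N\le2^n$ letters satisfies
\begin{equation}\label{word}
|g|_0\le8Ns+o(1).
\end{equation}

{\it Step 2: no gaps appear near the identity.} This is where we use the minimality of $q$. For $g$ near the identity, let $\xi_k(g)$ be the logarithm of $h_k(g)$, with translations measured in units of $s_k$. Choose a small $\epsilon>0$ such that every element of $G$ with logarithm of norm at most $2\epsilon$ has that logarithm in the Lie algebra of $G$. We can do this for all choices of origin in $B(p,20)$, and $\epsilon$ does not depend on $K$.

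Put $\epsilon_k=\epsilon-C\sum_{j<k}\beta_j$. By (\ref{hom}), for a suitable $C$, the inequality $|\xi_{k+1}(g)|\le\epsilon_{k+1}$ implies $|\xi_k(g)|\le\epsilon_k$. Call the level $k$ {\it linear} if those $\xi_k(g)$ of norm at most $\epsilon_k$ lie within $\epsilon/100$ of some $q$-dimensional subspace. Level $0$ is linear for large $i$.

Take any sequence of linear levels $k=k_i$. Let $G'$ be the limiting group and $\mathfrak g'$ its Lie algebra. Linearity gives $\dim\mathfrak g'\le q$, and minimality gives equality. So the limits of the $\xi_k(g)$ in question lie within $\epsilon/20$ of $\mathfrak g'$. Write the corresponding element of $G'$ as $\exp X\exp Y$, with $X\in\mathfrak g'$, $Y\perp\mathfrak g'$ and $|Y|\le\epsilon/10$. Then $\exp Y\in G'$. If $Y\ne0$, some power of it has logarithm orthogonal to $\mathfrak g'$ and of norm between $\epsilon/3$ and $\epsilon/2$, contradicting linearity. So all these limits lie in $\mathfrak g'$, and level $k+1$ is linear for large $i$.

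Applying this just before a first failure, we see that all levels are linear. The argument also shows that at every level the set of $\xi_k(g)$ of norm at most $\epsilon/2$ is within Hausdorff distance $o(1)$ of the $\epsilon/2$-ball in a Lie subalgebra.

\medskip

{\it Step 3: counting.} Choose a smooth map $\Phi$ from $[0,1]^d$ to a small neighbourhood of the identity in $G$, such that $t\mapsto\Phi(t)(0)$ sends opposite faces to sets at distance at least $c_0>0$. Here $c_0$ is independent of $K$. Fix $\epsilon'$ much smaller than $\epsilon$ and $c_0$. Triangulate the cube and label the vertices by elements of $\Gamma_0$ approximating $\Phi$, so that adjacent labels satisfy $|\xi_0(g^{-1}g')|\le\epsilon'$.

Suppose that adjacent labels satisfy $g^{-1}g'\in\Gamma_k$ and $|\xi_k(g^{-1}g')|\le\epsilon'$. By Step 2, we can fill first the edges and then the triangles in exponential coordinates, and approximate the fillings by elements of $\Gamma_k$. This gives a labelled subdivision in which adjacent labels satisfy $|\xi_k(g^{-1}g')|\le\epsilon'/4$. They therefore satisfy the hypothesis at level $k+1$.

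Each new label differs from an old one by an element of $\Gamma_k$ with displacement $O(\epsilon's_k)$, and these displacements are summable. So at level $n$ we have a triangulated cube in which adjacent labels differ by a letter, while labels on opposite faces satisfy $|g^{-1}g'|_0\ge c_0/2$.

Give the labels the word metric defined by the letters, truncated at $2^n$. By (\ref{word}), opposite faces are at distance at least $c/s$. We now use Besicovitch's argument. The distances to the $d$ faces through a corner define a piecewise linear map from the cube to $\bR^d$. By a degree argument its image contains a cube of side $c/s$. Each component changes by at most $1$ along an edge. Hence there are at least $cs^{-d}$ labels $g$ at mutual distance greater than $1$. The sets $gF\subset\Gamma_0$ are disjoint, which proves (\ref{count}).

\subsection{Moving loops and surfaces}

Here we prove Proposition 4. By (H1), a chart with uniform bounds exists at $(z,s)$ whenever $z\in N_A$ and $\rho(z)/C\le s\le1/2$.

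Parametrise $\gamma$, with speed at most $1$, by a circle whose length is a multiple of $\epsilon$ and at most $2|\gamma|$. Divide the circle into dyadic intervals of lengths $s\le\epsilon$. At each endpoint $t$ choose a ladder $z(t,s)\in B(\gamma(t),s)$ as in 2.4, with $z(t,s)=\gamma(t)$ when $\rho(\gamma(t))\ge s$. Its length up to scale $s$ is at most $4s$.

For each interval $I=[t,t']$ of length $s$ we construct a path $\gamma_I$ from $z(t,s)$ to $z(t',s)$, of length at most $12s$, on which $\rho\ge\kappa s$. Consider the path which goes up the ladder at $t$, along $\gamma_I$ and down the ladder at $t'$. Let $\ell(I)$ be the distance between the ends of its development. We prove at the same time that $\ell(I)\le2s$.

If $\rho\ge s$ on $\gamma(I)$, take $\gamma_I=\gamma|_I$, so that $\ell(I)\le s$. This covers all sufficiently short intervals. Otherwise let $I_1,I_2$ be the halves of $I$. Join $\gamma_{I_1}$, $\gamma_{I_2}$ and one step of each ladder, and lift the result to the chart at scale $s$. The ends of the lift are at distance at most
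$$\ell(I_1)+\ell(I_2)+8s+o(s)\le11s .$$
Join them as in (Q) to define $\gamma_I$. The lower bound for $\rho/s$ on this path depends only on the bound at its ends, so it does not deteriorate in the induction. By (Q) the two paths are joined by a homotopy of area $O(s^2)$ lying in some $N_{A'}$. By (D),
$$\ell(I)\le\ell(I_1)+\ell(I_2)+C\beta_Is,$$
where $\beta_I$ is the supremum of $s^2|\Riem|$ on the homotopy. Put $\beta_I=0$ when no homotopy is made. Since $\gamma(t)\in N_A$, we have $\sum_{J\ni t}\beta_J=o(1)$ uniformly in $t$. Therefore
$$\ell(I)\le s+C\int_I\ \sum_{t\in J\subset I}\beta_J\,dt\le2s,$$
which closes the induction.

The paths $\gamma_I$ with $|I|=\epsilon$ form $\gamma^*$. The total area of the homotopies is at most $C\sum_I|I|^2\le C\epsilon|\gamma|$. This proves the first part.

For the second part we work upwards through the dyadic scales $s\le\epsilon$, starting below the minimum of $\rho$ on the chain. At stage $s$, subdivide the chain very finely and leave alone the simplices on which $\rho\ge a_0s$. Using (Q) in charts, move the remaining vertices into $\{\rho\ge a_0s\}$. Then replace the edges by homotopic paths in $\{\rho\ge a_1s\}$, and fill the new boundaries of the triangles in $\{\rho\ge\kappa s\}$.

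The constants $a_1$ and $\kappa$ are determined in turn by $a_0$, so they are the same at every stage. The case $j=2$ of (Q) fills the prisms between the old and new triangles. Points move by $O(s)$ at stage $s$. They therefore stay within $O(s)$ of the original chain, and the charts needed at the next stage have uniform bounds. The boundary never moves. This completes the proof of Proposition 4, and so of Theorem 3.

\section{Proofs of Theorems 1 and 2}

We begin with Theorem 1. If $|\lambda|r^2\ge1$ then $|\Riem|^2\ge cr^{-4}$ everywhere, so $\Vol(M)\le CE(M)r^4$ and there is nothing to prove. Otherwise volume comparison holds at scale $r$ with absolute constants.

Choose a maximal $2r$-separated set of points $x_a\in K_r$. The balls $B(x_a,r)$ are disjoint and the balls $B(x_a,3r)$ cover $Z_r$. By Theorem 3, each $B(x_a,r)$ either carries homology or has $E(x_a,r)\ge c$, for an absolute $c>0$. There are at most $b_2(M)$ balls of the first type, and for these $\Vol\,B(x_a,3r)\le Cr^6$. For the others,
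$$\Vol\,B(x_a,3r)\le C\,\Vol\,B(x_a,r)\le Cr^4\int_{B(x_a,r)}|\Riem|^2 .$$
Summing over $a$ proves Theorem 1.

\medskip

For Theorem 2, suppose that $M$ contains no entire curve. By the decomposition theorem \cite{Be}, a finite cover of $M$ either has a torus factor or is projective with $h^{2,0}=0$. The first is excluded, so we may assume the second.

Fix a K\"ahler form $\omega_0$. By Brody's theorem \cite{Br}, holomorphic maps from the unit disc to $(M,\omega_0)$ have uniformly bounded derivative at the origin. Let $\omega$ be the Ricci-flat metric in an arbitrary K\"ahler class \cite{Y}. Pull it back to the ball of radius $\rho(x)$ in $T_xM$. The pulled-back structure has holomorphic coordinates on a ball of radius $c\rho(x)$, in which the metric is uniformly equivalent to the Euclidean one \cite{TY}. Applying Brody's bound to the linear discs in these coordinates, we obtain
$$\omega_0\le C\rho^{-2}\omega,$$
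with $C$ independent of $\omega$. Now $\{\rho\le t\}\subset Z_t$. Taking the trace, integrating, and using Theorem 1 and (\ref{CW}), we find that for every $r>0$
\begin{equation}\label{ineq}
[\omega_0]\cdot[\omega]^2\le C\int_M\rho^{-2}\le C\left(r^{-2}[\omega]^3+r^2\,c_2\cdot[\omega]+r^4b_2(M)\right).
\end{equation}

Let $\alpha$ be a class on the boundary of the K\"ahler cone. We claim that $\alpha^3=0$. Otherwise $\alpha$ is big, so $\alpha=H+D$ with $H$ ample and $D$ an effective $\bR$-divisor. The pair $(M,\epsilon D)$ is klt for small $\epsilon$. As $M$ has no rational curves, the cone theorem \cite{KM} shows that $K_M+\epsilon D\equiv\epsilon D$ is nef. Then $\alpha$ is ample, which is absurd.

In (\ref{ineq}), first let $[\omega]\rightarrow\alpha$ and then let $r\rightarrow0$. We get $[\omega_0]\cdot\alpha^2=0$, and hence $\alpha^2\cdot\alpha'=0$ for every nef class $\alpha'$. Since $h^{1,1}\ge2$, we can cut the K\"ahler cone by a plane containing $[\omega_0]$ and write $[\omega_0]=\alpha+\alpha'$, with both terms on the boundary. Every term in the expansion of $(\alpha+\alpha')^3$ vanishes. So $[\omega_0]^3=0$, and this contradiction proves Theorem 2.

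\section{Discussion}

\begin{enumerate}
\item The K\"ahler condition cannot be dropped from Theorem 3. The Riemannian Schwarzschild metric on $\bR^2\times S^4$ is Ricci-flat, with finite non-zero energy and volume growth of order $r^5$. So $E(x,r)\rightarrow0$ as $r\rightarrow\infty$, and no ball carries homology. This example belongs to the case $d=1$ of 2.2, where we used the identity (\ref{CW}) and the integrality of $c_2$.

\item The term involving $b_2(M)$ is needed even without collapsing. This is shown by the resolutions of $T^6/\bZ_3$ with small exceptional divisors discussed in \cite{CD1}.

\item Proposition 1 has an analogue in every dimension. What is special about threefolds is that $S$ has dimension at most two, so that $S/G$ is at most one-dimensional wherever the orbits are not discrete. This allowed us to find a closed hypersurface containing no stopped points. We do not know the right topological hypothesis in higher dimensions.

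\item The constants in Theorems 1 and 3 are absolute, but they are obtained by contradiction and we have no numerical bound for them.

\item Theorem 2 reduces Kobayashi's conjecture for Calabi-Yau threefolds to the case of Picard number one, where the K\"ahler class cannot be varied except by scaling. The argument produces an entire curve. It does not show that there is a rational one.
\end{enumerate}

\end{document}
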